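\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\bD}{\overline{\mathcal{D}}}
\newcommand{\bB}{\overline{B}}
\newcommand{\bI}{\overline{I}}
\newcommand{\bR}{\overline{R}}
\newcommand{\td}[1]{\widetilde{#1}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\title[Nonexistence of Smith-Toda complexes]{On the nonexistence of the
Smith-Toda complex $V(n)$ for $n \ge 2\sqrt{p-1}$}
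\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Smith-Toda complex $V(n)$ is a finite $p$-local spectrum with
Brown-Peterson homology $BP_*/(p,v_1,\ldots,v_n)$. L.~Nave proved that
$V((p+1)/2)$ does not exist for $p \ge 7$. We prove that, for $p \ge 17$,
the complex $V(n)$ does not exist for any $n \ge 2\sqrt{p-1}$. Thus the
smallest prime at which $V(n)$ exists grows at least quadratically with
$n$. The proof uses a new obstruction to realizing comodules killed by $p$,
which we evaluate in the cohomology of a Grassmannian.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime. A generalized Moore spectrum $M(i_0,\ldots,i_n)$ is a
finite $p$-local spectrum with
$$ BP_*M(i_0,\ldots,i_n) \cong BP_*/(p^{i_0},v_1^{i_1},\ldots,v_n^{i_n}). $$
Hopkins and Smith \cite{HS} showed that such spectra exist for suitable
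large exponents. The exponents control the periods of the resulting
families in the stable homotopy groups of spheres, so one wants to know how
small they can be. At the prime $2$, Behrens, Hill, Hopkins, and Mahowald
\cite{BHHM} proved that the minimal sequence begins $(1,4,32)$. At the
prime $3$ it begins $(1,1,9)$ \cite{BP}. At a general prime, the first
question about the minimal sequence is how many of its terms equal $1$.
This is the existence problem for the Smith-Toda complex
$V(n) = M(1,\ldots,1)$.

We summarize what is known. For $n = 1,2,3$, the complex $V(n)$ exists when
$p > 2n$, by work of Adams, Smith, and Toda \cite{Adams}, \cite{Smith},
\cite{Toda71}. Two recent preprints of OpenAI construct $V(4)$ at the prime
$1009$ \cite{OAI4}, and construct each $V(n)$ at some prime, without a bound
on that prime \cite{OAIn}. Angeltveit \cite{Angeltveit} has shown that
$V(4)$ exists for all $p \ge 11$.

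In the other direction, $V(1)$, $V(2)$, and $V(3)$ do not exist at the
primes $2$, $3$, and $5$, respectively \cite{Toda71}, \cite[Ch.~7]{Ravenel}.
The best general result is the theorem of Nave \cite{Nave} that
$V((p+1)/2)$ does not exist for $p \ge 7$. At the prime $2$, Carrick and
Hill \cite{CH} have found restrictions on the exponents at all heights.

All of these results are consistent with the rule that $V(n)$ exists
exactly when $p > 2n$. We show that neither this rule nor any other linear
rule is correct.

\begin{thm}\label{thm:main}
Suppose that $p \ge 17$ and $n \ge 2\sqrt{p-1}$. Then $V(n)$ does not exist
at $p$. More generally, if $J$ is a proper invariant ideal containing
$(p,v_1,\ldots,v_n)$, then there is no spectrum $X$ with
$BP_*X \cong BP_*/J$.
\end{thm}

\begin{cor}
Let $p \ge 17$. If $V(n)$ exists at $p$, then $p > 1 + n^2/4$.
\end{cor}

For $p \le 13$ the earlier bounds are at least as good as
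$\lceil 2\sqrt{p-1} \rceil$. Theorem~\ref{thm:main} improves on them at
every larger prime. The table gives the first excluded value of $n$.
\begin{center}
\begin{tabular}{c|cccccc}
$p$ & 17 & 19 & 23 & 29 & 101 & 1009 \\
\hline
Nave & 9 & 10 & 12 & 15 & 51 & 505 \\
Theorem~\ref{thm:main} & 8 & 9 & 10 & 11 & 20 & 64
\end{tabular}
\end{center}

The proof has a topological part and an algebraic part. Put $q = 2p-2$. A
$BP_*BP$-comodule $M$ killed by $p$ has a natural class
$$ e_M \in \Ext^{2,0}_{BP_*BP/p}(M,M), $$
the obstruction to lifting $M$ to $\ZZ/p^2$. Let $h_0 = [t_1]$ be the class
which detects $\alpha_1$.

\begin{thm}\label{thm:obstruction}
Let $p$ be odd, and let $X$ be a spectrum. Suppose that $M = BP_*X$ is
killed by $p$, is concentrated in degrees divisible by $q$, and has no
non-zero comodule endomorphism raising degree by $q$. Then
$$ h_0\, e_M^{p-1} = 0 \quad \text{in} \quad
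\Ext^{2p-1,q}_{BP_*BP/p}(M,M). $$
\end{thm}

\begin{thm}\label{thm:algebra}
Let $M = BP_*/(p,v_1,\ldots,v_n)$, where $2 \le n < p/2$. Then
$h_0\, e_M^{p-1}$ is non-zero if and only if $n^2 \ge 4(p-1)$.
\end{thm}

\begin{rmk}
The quadratic bound arises as follows. The cells of $V(n)$ correspond to
monomials in exterior generators $\tau_0,\ldots,\tau_n$. The class $e_M$
acts as a derivation which takes $\tau_{i+1}$ to $b_{i-1}\tau_i$ plus lower
terms, up to a unit. A single generator can be lowered at most $n$ times,
but a product of $r$ of the generators $\tau_1,\ldots,\tau_n$ can be lowered
$r(n-r)$ times. These products correspond to Schubert classes in the
Grassmannian of $r$-planes in $\mathbb{C}^n$, and $e_M$ behaves like the
hyperplane class. For example, when $p = 17$ and $n = 8$, the coefficient of
$\tau_1\tau_2\tau_3\tau_4$ in $e_M^{16}(\tau_5\tau_6\tau_7\tau_8)$ is
$$ 24024 \cdot b_0 b_1^2 b_2^3 b_3^4 b_4^3 b_5^2 b_6. $$
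The number $24024$ is the degree of the Grassmannian, and it is prime to
$17$. Most of the work lies in showing that such a cocycle, multiplied by
$h_0$, is not a coboundary.
\end{rmk}

\begin{rmk}
Theorem~\ref{thm:obstruction} is in the spirit of Toda's relation
$\alpha_1\beta_1^p = 0$ \cite{Toda68}. We deduce it from B\"okstedt's
calculation of $THH(\FF_p)$, by comparing Hochschild cohomology over $\ZZ$
and over the sphere. Dugger and Shipley \cite{DS} used the same comparison
to study differential graded algebras. Nave's argument is different: it
rests on differentials in a homotopy fixed point spectral sequence at height
$p-1$.
\end{rmk}

\begin{rmk}
We prove no existence theorem, and we do not claim that
Theorem~\ref{thm:main} is optimal. By Theorem~\ref{thm:algebra}, any
improvement requires a different obstruction. It is natural to ask whether
there is a constant $C$ such that $V(n)$ exists whenever $p > Cn^2$.
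\end{rmk}

\subsection*{Organization of the paper}

In Section~\ref{sec:e} we define the class $e_M$.

In Section~\ref{sec:filtered} we construct an Adams-Novikov filtration on an
endomorphism ring. In Section~\ref{sec:obstruction} we use its first two
layers to prove Theorem~\ref{thm:obstruction}. The remaining sections are
algebraic.

In Section~\ref{sec:reduction} we pass from $BP_*/(p,v_1,\ldots,v_n)$ to the
exterior powers of an $n$-dimensional comodule $W$ over the polynomial part
of the dual Steenrod algebra.

In Section~\ref{sec:W} we identify the class which $e_M$ induces on $W$, and
we remove the factor $h_0$ from the problem.

In Section~\ref{sec:group} we detect the resulting class in the cohomology
of an abelian group.

In Section~\ref{sec:main} we prove Theorems~\ref{thm:algebra} and
\ref{thm:main}.

\subsection*{Conventions}

From now on $p$ is odd, spectra are $p$-local, and $S$ is the $p$-local
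sphere. Rings in spectra are $E_1$-rings. We write $k = \FF_p$ and
$H = H\FF_p$. Comodules are graded right comodules, and the coaction on
$BP_*$ is $\eta_R$. In a derived category, $\Sigma^t$ is the internal shift,
$[s]$ is the triangulated shift, and $\Ext^{s,t}(M,N)$ is the group of maps
$\Sigma^tM \to N[s]$. The \emph{weight} of an element is its internal degree
divided by $q$. Thus $v_i$ and $t_i$ have weight
$$ w_i = 1 + p + \cdots + p^{i-1}. $$
We put
$$ I = (p,v_1,v_2,\ldots), \qquad \bB = BP_*/p, \qquad
M_n = BP_*/(p,v_1,\ldots,v_n). $$
The symbol $\doteq$ means equality up to a unit of $k$.

\section{Comodules killed by $p$}\label{sec:e}

By the derived category of a flat Hopf algebroid we mean the totalization
of the derived $\infty$-categories of graded modules over the rings in its
cobar construction. It is symmetric monoidal, and its $\Ext$ groups between
comodules are the usual ones. Let $\DD$ and $\bD$ be the derived categories
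of $BP_*BP$ and $BP_*BP/p$. The rings in the cobar construction of $BP_*BP$
are torsion free, so $\bD$ is the category of $k$-modules in the
$\ZZ_{(p)}$-linear category $\DD$.

Let $E = k \otimes^L_{\ZZ_{(p)}} k$. Its homotopy is exterior on a class of
degree $1$. Therefore $\Ext^*_E(k,k) = k[\sigma]$, where $\sigma$ is the
connecting map in the triangle
$$ k[1] \to E \to k \xrightarrow{\sigma} k[2]. $$
An $E$-module $Z$ is a $k$-bimodule over $\ZZ_{(p)}$, so it defines an
endofunctor $Z \otimes_k -$ of $\bD$. For $M,N \in \bD$ there is a natural
equivalence
\begin{equation}\label{eq:adjunction}
\RHom_{\bD}(Z \otimes_k M, N) \simeq \RHom_E(Z, \RHom_{\DD}(M,N)).
\end{equation}
Indeed, the two sides agree for $Z = E$, and both take colimits in $Z$ to
limits.

Define $e_M = \sigma \otimes_k M$. It is natural in $M \in \bD$, it commutes
with shifts, and it lies in a triangle
\begin{equation}\label{eq:e}
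M[1] \to \bB \otimes^L_{BP_*} M \to M \xrightarrow{e_M} M[2].
\end{equation}
This is the cohomology operator of the hypersurface $p = 0$, in the sense of
\cite{Eisenbud}. Under (\ref{eq:adjunction}), composition with $e_M$
corresponds to composition with $\sigma$.

\begin{lem}\label{lem:Leibniz}
Let $M = M_n$, and let $\mu: M \otimes^L_{\bB} M \to M$ be the product. Then
$$ e_M \circ \mu = \mu \circ (e_M \otimes 1 + 1 \otimes e_M). $$
\end{lem}

\begin{proof}
The connective covers of $\bB \otimes^L_{BP_*} M$ make it a filtered
commutative algebra in $\bD$. We have $\gr^0 = M$ and $\gr^1 = M[1]$, with
the evident $M$-module structure, and the connecting map
$\gr^0 \to \gr^1[1]$ is $e_M$. The first connecting map of a tensor product
of filtered objects is the sum of the connecting maps of the factors. The
lemma follows because the product is a filtered map.
\end{proof}

\begin{lem}\label{lem:range}
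Suppose that $1 \le n < p$, and that $J$ is a proper invariant ideal
containing $(p,v_1,\ldots,v_n)$. Then the projection induces an isomorphism
$$ \Ext^{*,q}_{\bD}(M_n,M_n) \to \Ext^{*,q}_{\bD}(M_n,BP_*/J). $$
\end{lem}

\begin{proof}
The triangles $\Sigma^{qw_i}M_{i-1} \to M_{i-1} \to M_i$ build $M_n$ out of
shifts of $\bB$ whose generators have weight at most
$$ w_1 + \cdots + w_n < pw_n = w_{n+1} - 1. $$
The kernel $N$ of the projection lies in weights $\ge w_{n+1}$, and so does
its cobar complex. Hence $\Ext^{*,q}_{\bD}(M_n,N) = 0$.
\end{proof}

\section{A filtered endomorphism ring}\label{sec:filtered}

We need a multiplicative Adams-Novikov filtration on an endomorphism ring.
It plays the role which the modified Adams spectral sequence plays in
\cite{BHHM}. We obtain it from the construction of Gheorghe, Isaksen,
Krause, and Ricka \cite{GIKR}; see also \cite{Pstragowski}.

Filtrations are decreasing, and filtered spectra are given the Day
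convolution product. For a ring $Q$, let $Q/S$ be the cofiber of the unit.
A filtered ring $R = (R^0 \leftarrow R^1 \leftarrow \cdots)$ has a natural
map
$$ \partial_R : (\gr^0 R)/S \to (\gr^0 R)/R^0 \simeq \Sigma R^1
\to \Sigma \gr^1 R. $$

\begin{prop}\label{prop:filtered}
Suppose that $M = BP_*X$ is concentrated in degrees divisible by $q$. There
is a filtered ring $R$ with the following properties.
\begin{enumerate}
\item $\gr^0 R \simeq \RHom_{\DD}(M,M)$ as a ring.
\item $\gr^1 R \simeq \RHom_{\DD}(\Sigma^qM,M)[q]$ as a bimodule over this
ring.
\item The image of the map on $\pi_q$ induced by
$$ H\ZZ_{(p)}/S \to (\gr^0R)/S \xrightarrow{\partial_R} \Sigma \gr^1 R $$
contains $h_0 \cdot 1_M \in \Ext^{1,q}_{\DD}(M,M)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A^m = MU^{\wedge (m+1)}$. The towers $\tau_{\ge 2*}A^m$ form a
cosimplicial filtered $E_\infty$-ring. Let $\mathcal{F}$ be the totalization
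of their module categories. For each map $[0] \to [m]$, the map
$$ \tau_{\ge 2*}A^m \wedge_{\tau_{\ge 2*}A^0} \tau_{\ge 2*}(A^0 \wedge X)
\to \tau_{\ge 2*}(A^m \wedge X) $$
is an equivalence on associated graded objects, by flatness. Both sides are
$2j$-connective in filtration $j$, so they are complete, and the map is an
equivalence. The modules $\tau_{\ge 2*}(A^m \wedge X)$ therefore define an
object of $\mathcal{F}$. Let $\td{R}_X$ be its filtered endomorphism ring.

The functor $\gr$ is given by smashing with a dualizable filtered spectrum,
so it commutes with limits and with internal mapping objects. Modules over
$\gr \tau_{\ge 2*}A^m$ are complexes of evenly graded $\pi_*A^m$-modules, in
which the part of internal degree $2j$ has been suspended $2j$ times. The
$p$-local Hopf algebroids $MU_*MU$ and $BP_*BP$ are equivalent. It follows
that
$$ \gr^j \td{R}_X \simeq \RHom_{\DD}(\Sigma^{2j}M,M)[2j], $$
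compatibly with composition. This vanishes unless $p-1$ divides $j$. The
filtered ring defined by $R_X^j = \td{R}_X^{j(p-1)}$, for $j \ge 0$,
therefore satisfies (1) and (2).

The sphere gives the unit of $\mathcal{F}$. So there is a map of filtered
rings $R_S \to R_X$, which sends $z$ to $z \cdot 1_M$ on $\Ext$ groups, and
it suffices to prove (3) for $X = S$. In that case $R_S^0 = S$ and
$\gr^0R_S = H\ZZ_{(p)}$. The spectral sequence of $R_S$ is the Adams-Novikov
spectral sequence, in which $h_0$ detects $\alpha_1$.
\end{proof}

\section{An obstruction to realization}\label{sec:obstruction}

For a ring $Q$, let $L(Q)$ be the $Q$-bimodule which is the fiber of the
product $Q \wedge Q \to Q$. The right unit splits the product. This
identifies the spectrum $L(Q)$ with $(Q/S) \wedge Q$, and gives a natural
map $u: Q/S \to L(Q)$.

\begin{lem}\label{lem:derivation}
Let $R = (R^0 \leftarrow R^1 \leftarrow \cdots)$ be a filtered ring, and put
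$\bR = \gr^0 R$. There is a map of $\bR$-bimodules
$\delta : L(\bR) \to \Sigma\gr^1R$ with $\delta \circ u \simeq \partial_R$.
\end{lem}

\begin{proof}
Regard $\bR$ as a filtered ring which is zero in positive filtration, so
that $R \to \bR$ is a map of filtered rings. Let $Z$ be the fiber of
$\bR \wedge_R \bR \to \bR$. It is a filtered $\bR$-bimodule. The right unit
identifies it, as an $R$-bimodule, with $(\bR/R) \wedge_R \bR$.

We have $\gr^0(\bR/R) = 0$ and $\gr^1(\bR/R) = \Sigma\gr^1R$. Since $\gr$ is
monoidal, the $R$-bimodule map $\bR/R \to Z$ is an equivalence on $\gr^0$
and $\gr^1$. Define $\delta$ to be the composite
$$ L(\bR) \to Z^0 \simeq Z^1 \to \gr^1 Z \simeq \Sigma \gr^1R. $$
The composite $\bR/S \to L(\bR) \to Z^0$ is the same as
$\bR/S \to \bR/R^0 \to Z^0$. This identifies $\delta \circ u$ with
$\partial_R$.
\end{proof}

We identify $H$-bimodules with $H \wedge H$-modules. There is a ring map
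$H \wedge H \to E$. In degrees $\le q$, the algebra $\pi_*(H \wedge H)$ has
basis $1,\tau_0,\xi_1$, in degrees $0,1,q$.

\begin{lem}\label{lem:compare}
Let $Y$ be an $E$-module with $\pi_iY = 0$ for $i > q$. Then the restriction
map
$$ \pi_0\RHom_E(H,Y) \to \pi_0\RHom_{H \wedge H}(H,Y) $$
is a bijection.
\end{lem}

\begin{proof}
The map is induced by the counit $E \wedge_{H \wedge H} H \to H$. The
cofiber of $H \wedge H \to E$ is $(q+1)$-connective. Hence so is the cofiber
of the section $H \to E \wedge_{H\wedge H} H$, and so is the fiber of the
counit. The space of maps from that fiber to $Y$ is contractible.
\end{proof}

The bimodule $\tau_{\le q}L(H)$ has two non-zero homotopy groups, so there
is a triangle of bimodules
\begin{equation}\label{eq:kappa}
H \xrightarrow{\kappa} \Sigma^qH \to \tau_{\le q}L(H) \to \Sigma H.
\end{equation}

\begin{lem}\label{lem:kappa}
We have $\kappa \doteq \sigma^{p-1}$.
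\end{lem}

\begin{proof}
By Lemma~\ref{lem:compare}, the map $\kappa$ is a multiple of
$\sigma^{p-1}$. If it were zero, there would be a non-zero bimodule map
$L(H) \to \Sigma^qH$. The group of such maps is dual to
$$ \pi_q(H \wedge_{H \wedge H} L(H)) \cong THH_{q+1}(\FF_p). $$
By B\"okstedt's theorem, $THH_*(\FF_p)$ is polynomial on a class of degree
$2$ (see \cite{BCS}). So this group is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Let $R$ be the filtered ring of Proposition~\ref{prop:filtered}. The
connective cover of $\bR = \RHom_\DD(M,M)$ is a discrete ring killed by $p$.
So the map $H\ZZ_{(p)} \to \bR$ factors through a ring map $H \to \bR$, which
is the $k$-module structure of $M$. Put
$$ Y = \Sigma \gr^1 R = \RHom_\DD(\Sigma^qM,M)[q+1]. $$
Its $H$-bimodule structure is restricted from the $E$-module structure in
(\ref{eq:adjunction}). The hypothesis on endomorphisms of $M$ says that
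$\pi_iY = 0$ for $i > q$.

The bimodule map $L(H) \to L(\bR) \to Y$ given by
Lemma~\ref{lem:derivation} therefore factors through $\tau_{\le q}L(H)$. Let
$a: \Sigma^qH \to Y$ be its restriction along the middle map of
(\ref{eq:kappa}). Then $a \circ \kappa = 0$. By Lemma~\ref{lem:compare} and
(\ref{eq:adjunction}), we may regard $a$ as an element of
$\Ext^{1,q}_{\bD}(M,M)$. By Lemma~\ref{lem:kappa}, the relation becomes
$$ a\, e_M^{p-1} = 0 \quad \text{in} \quad \Ext_{\bD}^{q+1,q}(M,M). $$

It remains to see that $h_0 \cdot 1_M$ is a scalar multiple of $a$. Since
$Y$ is $q$-truncated, a bimodule map $\Sigma^qH \to Y$ is determined by its
effect on $\pi_q$. By Lemma~\ref{lem:derivation} and the naturality of $u$,
the composite in Proposition~\ref{prop:filtered}(3) factors as
$$ H\ZZ_{(p)}/S \to H/S \xrightarrow{u} L(H) \to Y. $$
So $h_0 \cdot 1_M$ lies in the image of $\pi_qL(H)$, which is the image of
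$\pi_q(a)$.
\end{proof}

\section{Reducing the computation to exterior powers}\label{sec:reduction}

Throughout Sections~\ref{sec:reduction}--\ref{sec:group} we assume that
$2 \le n < p/2$. Let
$$ P = BP_*BP/I = k[t_1,t_2,\ldots], \qquad
\Delta(t_m) = \sum_{i=0}^m t_i \otimes t_{m-i}^{p^i}, $$
where $t_0 = 1$. Let $\Phi = k \otimes^L_{\bB} -$. This is a symmetric
monoidal functor from $\bD$ to the derived category of $P$. Put
$$ K = \Phi(M_n), \qquad e = \Phi(e_{M_n}) : K \to K[2]. $$
Then $K$ is a commutative algebra. Its homology is the exterior algebra
$\Lambda^*W$ on
$$ W = \Tor_1^{\bB}(k,M_n) = k\{\tau_1,\ldots,\tau_n\}, $$
where $\tau_j$ is the class of $v_j$, and has weight $w_j$. The formula for
$\eta_R(v_j)$ modulo $I^2$ \cite[Sec.~4.3]{Ravenel} gives the coaction
\begin{equation}\label{eq:coaction}
\psi(\tau_j) = \sum_{i=1}^j \tau_i \otimes t_{j-i}^{p^i}.
\end{equation}
For $r \le n$, the comodule $\Lambda^rW$ is a summand of $W^{\otimes r}$,
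because $r < p$.

\begin{lem}\label{lem:weights}
Suppose that $0 \le r < r' \le n$, and that $N$ and $N'$ are subquotients of
$W^{\otimes r}$ and $W^{\otimes r'}$. Then $\Ext_P^{*,0}(N,N') = 0$.
\end{lem}

\begin{proof}
The May spectral sequence for $\Ext_P(k,k)$ has $E_1$-term
$\Lambda[h_{i,j}] \otimes k[b_{i,j}]$, where $h_{i,j}$ has weight $p^jw_i$
and $b_{i,j}$ has weight $p^{j+1}w_i$ \cite[Sec.~3.2]{Ravenel}. In weights
below $w_{n+1}$, the only generators of weight prime to $p$ are
$h_{1,0},\ldots,h_{n,0}$, and their weights are $1$ modulo $p$. In this
range, $\Ext_P(k,k)$ is therefore concentrated in weights congruent to one
of $0,1,\ldots,n$ modulo $p$.

Filter $N$ and $N'$ by degree. The weights of $\Ext_P(k,k)$ which contribute
to $\Ext_P^{*,0}(N,N')$ are at most $nw_n < w_{n+1}$. They are congruent to
$p-(r'-r)$, which lies strictly between $n$ and $p$.
\end{proof}

The $k$-invariants of $K$ lie in groups
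$\Ext_P^{*,0}(\Lambda^rW,\Lambda^{r'}W)$ with $r < r'$, so they vanish.
Choose a map $\iota_1: W[1] \to K$ which is the identity on $H_1$. Let
$$ \iota_r: W[1]^{\otimes r} \to K $$
be its $r$-fold product, and let $\iota_0$ be the unit. Since $K$ is
commutative, $\iota_r$ factors through $\Lambda^rW[r]$. These maps give an
equivalence
\begin{equation}\label{eq:splitting}
\bigoplus_{r=0}^n \Lambda^rW[r] \simeq K.
\end{equation}
We have $e\iota_0 = 0$, because $e_{\bB}$ lies in
$\Ext^{2,0}_{\bD}(\bB,\bB) = 0$. By Lemma~\ref{lem:weights},
\begin{equation}\label{eq:e1}
e\iota_1 = \iota_1 e_1 + \iota_0 h
\end{equation}
for unique classes $e_1 \in \Ext_P^{2,0}(W,W)$ and
$h \in \Ext_P^{1,0}(W,k)$. Let
$$ e_r \in \Ext_P^{2,0}(\Lambda^rW,\Lambda^rW) $$
be the image of $e_1$ under the comodule map
$\End(W) \to \End(\Lambda^rW)$ which extends an endomorphism as a
derivation.

\begin{prop}\label{prop:diagonal}
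With respect to (\ref{eq:splitting}), the diagonal entries of $h_0e^{p-1}$
are the classes $h_0e_r^{p-1}$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:Leibniz}, the map $e\iota_r$ is the sum of the $r$ terms
obtained by applying (\ref{eq:e1}) to one factor. So $e$ has only two
components on $\Lambda^rW[r]$. One is $e_r$, and the other takes values in
the summand indexed by $r-1$. Thus $e$ is triangular with diagonal entries
$e_r$. Multiplication by $h_0$ is diagonal.
\end{proof}

\section{Calculation of $e_1$}\label{sec:W}

Let $G = \Spec k[t_1,\ldots,t_n]$. Its points in a commutative $k$-algebra
$Q$ are the units
$$ 1 + t_1F + \cdots + t_nF^n $$
of the twisted polynomial ring over $Q$ in which $Fa = a^pF$ and
$F^{n+1} = 0$. The cobar complexes of $P$ and of $k[t_1,\ldots,t_n]$ agree in
weights below $w_{n+1}$. The $\Ext$ groups which follow involve only weights
$\le nw_n+1 < w_{n+1}$. We may therefore regard them as graded pieces of the
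cohomology of $G$. As usual, $h_i = [t_1^{p^i}]$, and $b_i$ is the class of
$$ \sum_{0<j<p} \tfrac{1}{p}\tbinom{p}{j}\,
t_1^{jp^i} \otimes t_1^{(p-j)p^i}. $$

\subsection*{The Witt vector class}

By (\ref{eq:coaction}), the representation $W$ is the Frobenius twist
$\rho^{(1)}$ of the upper triangular representation $\rho$ with entries
$\rho_{ij} = t_{j-i}^{p^{i-1}}$. Let $[\rho(g)]$ be the entrywise
Teichm\"uller lift of $\rho(g)$ to the Witt vectors $\WW_2(Q)$. Define a
matrix $\omega(g,g')$ by
$$ [\rho(g)][\rho(g')] = [\rho(gg')] + V\omega(g,g'), $$
where $V$ is the Verschiebung. Since $[a]\cdot Vb = V(a^pb)$, associativity
gives
\begin{equation}\label{eq:cocycle}
\rho^{(1)}(g)\,\omega(g',g'') - \omega(gg',g'') + \omega(g,g'g'')
- \omega(g,g')\,\rho^{(1)}(g'') = 0.
\end{equation}
The matrix $\omega$ is strictly upper triangular, and its $(i,j)$ entry has
weight $w_j - w_i$. So it defines a class $\omega \in \Ext_P^{2,0}(W,W)$.
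This is the pullback of the Witt vector class of $GL_n$ \cite{vdK}. Its
restriction to $G(k)$ classifies the pullback of the extension
$GL_n(\ZZ/p^2) \to GL_n(k)$.

\begin{lem}\label{lem:onedim}
The group $\Ext^{2,0}_P(W,W)$ is spanned by $\omega$.
\end{lem}

\begin{proof}
We use matrices of reduced cobar cochains, with the differential displayed
in (\ref{eq:cocycle}). In internal degree zero and positive cohomological
degree, these matrices are strictly upper triangular. Filter them by
distance from the diagonal. The $(i,j)$ entry then contributes the part of
$\Ext^2_P(k,k)$ of weight
$$ w_j - w_i = p^i + \cdots + p^{j-1}. $$

By Liulevicius \cite{Liulevicius}, the group $\Ext_P^2(k,k)$ has a basis
consisting of the classes $b_m$, of weight $p^{m+1}$, the products $h_mh_l$
with $l \ge m+2$, and one class in each of the weights $2p^m+p^{m+1}$ and
$p^m+2p^{m+1}$. So only the entries with $j = i+1$ contribute. A class is
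thus determined by the scalars $a_1,\ldots,a_{n-1}$ for which its $(i,i+1)$
entry represents $a_ib_{i-1}$.

The $(i,i+2)$ entry of the cocycle condition gives
$$ a_{i+1}\,h_ib_i = a_i\,b_{i-1}h_{i+1} \quad \text{in} \quad H^3(G,k). $$
On the subgroup of order $p$ in $G(k)$ generated by $1+F$, the classes
$h_ib_i$ and $b_{i-1}h_{i+1}$ restrict to the same non-zero class. Hence all
the $a_i$ are equal. For $\omega$ they are non-zero, by the formula for Witt
vector addition.
\end{proof}

\begin{prop}\label{prop:e1}
We have $e_1 \doteq \omega$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:onedim}, it suffices to show that $e_1 \ne 0$. Modulo $p$
we have
$$ \eta_R(v_2) = v_2 + v_1\theta, \qquad \theta = t_1^p - v_1^{p-1}t_1. $$
The cocycle $\theta$ classifies an extension of comodules
\begin{equation}\label{eq:C}
0 \to \Sigma^q\bB \to C \to \Sigma^{(p+1)q}\bB \to 0.
\end{equation}
Sending the generators to $v_1$ and $v_2$ gives a map from $C$ to the ideal
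$\bI = (v_1,\ldots,v_n)$ of $\bB$. This identifies $\Phi(C)$ with
$W' = k\{\tau_1,\tau_2\}$. Let $j: W' \to W$ be the inclusion.

The object $\Phi(\bI)[1]$ is the cofiber of $\iota_0$, so it is the sum of
the terms of (\ref{eq:splitting}) with $r \ge 1$. By
Lemma~\ref{lem:weights}, the map $\Phi(C) \to \Phi(\bI)$ has $j$ as its only
non-zero component. Naturality of the classes $e_{(-)}$ now gives
$$ j \circ \Phi(e_C) = \pm\, e_1 \circ j. $$
Composition with $j$ is injective on $\Ext^{2,0}_P(W',W')$, because all
weights of $W/W'$ exceed those of $W'$. So it is enough to show that
$\Phi(e_C) \ne 0$.

By (\ref{eq:e}), the fiber of $\Phi(e_C)$ is $Y = k \otimes^L_{BP_*} C$. The
sequence (\ref{eq:C}) gives a triangle
$$ Y' \to Y \to Y'' \to Y'[1], $$
where $Y'$ and $Y''$ are copies of $k \oplus k[1]$ in weights $1$ and $p+1$.
There are no maps from $Y'$ to any $Y''[s]$, so this triangle is determined
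by $Y$. The splittings of $Y'$ and $Y''$ are also unique. The component
$k \to k[2]$ of the connecting map is the reduction modulo $I$ of the
Bockstein of $\theta$. That Bockstein is $\beta_1$, and expanding
$\Delta(t_1)^p$ shows that its reduction is $\pm b_0 \ne 0$.

If $\Phi(e_C)$ were zero, then $Y$ would be $W' \oplus W'[1]$, for which
this component vanishes.
\end{proof}

\subsection*{Removing the factor $h_0$}

Let $\mathfrak{g}$ be the Lie algebra of $G$. If $\epsilon^2 = 0$, then
$F\epsilon = 0$, and so
$$ g(1+\epsilon x)g^{-1} = 1 + \epsilon xg^{-1} \qquad
\text{for } x \in \mathfrak{g}. $$
Comparison with (\ref{eq:coaction}) shows that $dt_j \mapsto \tau_j$ is an
isomorphism of graded comodules $\mathfrak{g}^* \cong W$. Note also that
$\mathfrak{g}$ acts trivially on $W$, since $W$ is a Frobenius twist.

The following operator is a form of the de Rham differential of $BG$
(compare \cite{Bott}).

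\begin{lem}\label{lem:nabla}
For representations $N$ of $G$ on which $\mathfrak{g}$ acts trivially, there
is a natural map
$$ \nabla: H^s(G,N) \to H^{s-1}(G, W \otimes N). $$
It preserves internal degree, it is a derivation for cup products, and
$\nabla h_0 = \tau_1$.
\end{lem}

\begin{proof}
We use homogeneous cochains. These are the equivariant maps
$f: G^{s+1} \to N$ which vanish when two adjacent arguments agree. For
$x \in \mathfrak{g}$, put $\gamma = 1+\epsilon x$, and define $\nabla f$ by
$$ \epsilon \cdot (\nabla f)(g_0,\ldots,g_{s-1})(x) =
\sum_{i=0}^{s-1} (-1)^i
f(g_0,\ldots,g_i,\gamma g_i,\ldots,\gamma g_{s-1}). $$
The sum vanishes at $\epsilon = 0$, and it defines a homogeneous cochain
with values in $\mathfrak{g}^* \otimes N$.

The right side is the prism homotopy between $f$ and its translate
$\gamma^*f$. We have $\gamma^*f = f$, because $f$ is equivariant and
$\gamma$ acts trivially on $N$. So $\nabla$ anticommutes with the
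differential. For a cup product, we divide the sum according to the factor
which contains the pair $(g_i,\gamma g_i)$. Using $\gamma^*f' = f'$, this
gives
$$ \nabla(f \cup f') = \nabla f \cup f' + (-1)^s f \cup \nabla f'. $$
The construction commutes with the action of $\mathbb{G}_m$ which defines
the grading. Finally, $h_0$ is represented by $t_1(g_1) - t_1(g_0)$, so
$\nabla h_0 = dt_1$.
\end{proof}

\begin{cor}\label{cor:nabla}
For $1 \le r \le n$, we have
$$ \nabla(h_0e_r^{p-1}) = \tau_1 \otimes e_r^{p-1} \quad \text{in} \quad
\Ext_G^{2p-2}(\Lambda^rW, W \otimes \Lambda^rW). $$
\end{cor}

\begin{proof}
The class $\nabla e_1$ lies in $\Ext_P^{1,0}(W, W \otimes W)$, which is zero
by Lemma~\ref{lem:weights}. By naturality, $\nabla e_r = 0$. Now apply the
Leibniz rule.
\end{proof}

\section{A calculation in group cohomology}\label{sec:group}

The aim of this section is the following result.

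\begin{prop}\label{prop:nonzero}
If $1 \le r < n$ and $r(n-r) \ge p-1$, then
$\tau_1 \otimes e_r^{p-1} \ne 0$.
\end{prop}

Let $\td{\Gamma}$ be the free abelian group on $g_1,\ldots,g_{r+1}$, and let
$\Gamma$ be its quotient by $g_1^p$. Let $y \in H^2(\Gamma,\ZZ)$ be the
class of the extension
\begin{equation}\label{eq:extension}
\ZZ \to \td{\Gamma} \to \Gamma.
\end{equation}
The group $G(k)$ is abelian of exponent $p$, so $g_l \mapsto 1+F^l$ defines
a homomorphism $\Gamma \to G(k)$. Under $\tau_j \mapsto F^{n-j}$, the
restriction of $W$ to $\Gamma$ is
$$ U = k[F]/(F^n), $$
with $g_l$ acting as multiplication by $1+F^l$. We identify $U^{\otimes r}$
with $k[F_1,\ldots,F_r]/(F_i^n)$, and $\Lambda^rU$ with its alternating
part. Symmetric power series in $F_1,\ldots,F_r$ act on $\Lambda^rU$ by
$\Gamma$-endomorphisms.

\begin{lem}\label{lem:restriction}
Let $\ell(F) = \sum_{0<j<p} \frac{1}{p}\binom{p}{j}F^j$, and let
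$\lambda = \ell(F_1) + \cdots + \ell(F_r)$. Then
$e_r|_\Gamma \doteq y\lambda$.
\end{lem}

\begin{proof}
The formula $g_l \mapsto 1+F^l$ defines an action of $\td{\Gamma}$ on
$(\ZZ/p^2)[F]/(F^n)$, in which $g_1^p$ acts as $1+p\ell(F)$. So the pullback
to $\Gamma$ of the extension $GL_n(\ZZ/p^2) \to GL_n(k)$ is the pushout of
(\ref{eq:extension}) along $1 \mapsto \ell(F)$. That is,
$\omega|_\Gamma = \pm y\,\ell(F)$. The lemma follows from
Proposition~\ref{prop:e1} and the definition of $e_r$.
\end{proof}

We recall some standard facts about symmetric functions and Grassmannians
\cite{Fulton}. The module $\Lambda^rU$ is generated over the symmetric
polynomials by the Vandermonde determinant. The Schur polynomial $s_\mu$
carries this generator to
$$ F^{\mu_1+r-1} \wedge F^{\mu_2+r-2} \wedge \cdots \wedge F^{\mu_r}. $$
So the annihilator of $\Lambda^rU$ is spanned by the $s_\mu$ with
$\mu_1 > n-r$. As an ideal, it is generated by the complete symmetric
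polynomials $s_{n-r+1},\ldots,s_n$. The quotient is the mod $p$ cohomology
of the Grassmannian of $r$-planes in $\mathbb{C}^n$.

\begin{lem}\label{lem:Pieri}
If $r(n-r) \ge p-1$, then $\lambda^{p-1}$ acts non-trivially on
$\Lambda^rU$.
\end{lem}

\begin{proof}
The module $\Lambda^rU$ is graded, and the term of lowest degree in
$\lambda$ is $s_1$. So it suffices to treat $s_1^{p-1}$. By Pieri's rule,
$$ s_1^{p-1} = \sum_\mu f^\mu s_\mu, $$
where $\mu$ runs over the partitions of $p-1$ with at most $r$ parts, and
$f^\mu$ is the number of standard tableaux of shape $\mu$. By the hook
length formula, $f^\mu$ divides $(p-1)!$, so it is prime to $p$. The
hypothesis ensures that one of these partitions has $\mu_1 \le n-r$.
\end{proof}

\begin{lem}\label{lem:injective}
Multiplication by $y$ is injective on
$\Ext^*_\Gamma(\Lambda^rU, U \otimes \Lambda^rU)$.
\end{lem}

\begin{proof}
Put $N = U \otimes \Lambda^rU$. By the Gysin sequence of
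(\ref{eq:extension}), it suffices to show that the inflation map
\begin{equation}\label{eq:inflation}
\Ext_\Gamma^*(\Lambda^rU,N) \to \Ext^*_{\td{\Gamma}}(\Lambda^rU,N)
\end{equation}
is surjective.

Let $T$ be the ring of symmetric power series over $k$ in the $r+1$
variables $F_0,\ldots,F_r$. Map $k[\td{\Gamma}]$ to $T$ by
$$ g_l \mapsto \prod_{i=0}^r (1+F_i^l). $$
The leading term of $g_l - 1$ is the $l$th power sum. Since $r+1 < p$, the
first $r+1$ power sums freely generate the symmetric polynomials. So $T$ is
the completion of $k[\td{\Gamma}]$ at its augmentation ideal. The completion
of $k[\Gamma]$ is $T/(f)$, where
$$ f = \prod_{i=0}^r(1+F_i^p) - 1. $$
Both of our modules are finite dimensional and unipotent, so
(\ref{eq:inflation}) is the change of rings map
$\Ext_{T/(f)} \to \Ext_T$.

The ring $T$ acts on $N \subset k[F_0,\ldots,F_r]/(F_i^n)$ by
multiplication. It acts on $\Lambda^rU$ through the substitution $F_0 = 0$.
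Hence $\Lambda^rU \cong T/\mathfrak{a}$, where $\mathfrak{a}$ is generated by
$$ f_0 = F_0F_1\cdots F_r \qquad \text{and} \qquad
f_j = s_{n-r+j}(F_0,\ldots,F_r), \quad 1 \le j \le r. $$
These $r+1$ elements form a regular sequence, because $T/\mathfrak{a}$ has
finite length. The ideal $\mathfrak{a}$ also contains $s_{n+1}$.

We claim that
\begin{equation}\label{eq:f}
f = \sum_{j=0}^r u_jf_j, \qquad \text{with $u_j \in T$ and $u_jN = 0$.}
\end{equation}
Compare coefficients of $z^{n+1}$ in the identity
$$ \frac{1}{1-F_iz} = \Big(\sum_{m \ge 0} s_mz^m\Big)
\prod_{j \ne i}(1-F_jz). $$
This expresses $F_i^{n+1}$ as a combination of $s_{n-r+1},\ldots,s_{n+1}$
over $k[[F_0,\ldots,F_r]]$. Since $p \ge 2n+1$, the element $F_i^p$ is a
multiple of $F_i^n \cdot F_i^{n+1}$. So $f = \sum u_jf_j$ for some power
series $u_j$ in the ideal $(F_0^n,\ldots,F_r^n)$. Averaging over
permutations of the variables, we may take the $u_j$ to be symmetric. They
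still lie in this ideal, so they annihilate $N$. This proves (\ref{eq:f}).

Let $\mathcal{K} = T\langle \xi_0,\ldots,\xi_r\rangle$, with $d\xi_j = f_j$,
be the Koszul resolution of $T/\mathfrak{a}$ over $T$. By a theorem of Tate
\cite[Thm.~4]{Tate}, a free resolution of $T/\mathfrak{a}$ over $T/(f)$ is
obtained by adjoining to $\mathcal{K}/f$ a divided power variable $\eta$ of
degree $2$, with $d\eta = \sum u_j\xi_j$. Apply $\Hom(-,N)$ to this
resolution. Since the $u_j$ annihilate $N$, the result is a direct sum of
shifted copies of the complex $\Hom_T(\mathcal{K},N)$, one for each divided
power of $\eta$. The change of rings map is the projection onto the
unshifted copy. It is therefore surjective on cohomology.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonzero}]
By Lemma~\ref{lem:restriction}, the restriction of
$\tau_1 \otimes e_r^{p-1}$ to $\Gamma$ is a unit multiple of $y^{p-1}\phi$,
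where
$$ \phi: \Lambda^rU \to U \otimes \Lambda^rU, \qquad
\phi(m) = F^{n-1} \otimes \lambda^{p-1}m. $$
By Lemma~\ref{lem:Pieri}, the map $\phi$ is a non-zero element of
$\Ext^0_\Gamma$. By Lemma~\ref{lem:injective}, we have $y^{p-1}\phi \ne 0$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:algebra}]
Suppose that $n^2 \ge 4(p-1)$, and take $r = \lfloor n/2 \rfloor$. Then
$$ r(n-r) = \lfloor n^2/4 \rfloor \ge p-1. $$
By Proposition~\ref{prop:nonzero} and Corollary~\ref{cor:nabla}, we have
$h_0e_r^{p-1} \ne 0$. By Proposition~\ref{prop:diagonal}, this class is an
entry of $\Phi(h_0e_M^{p-1})$. So $h_0e_M^{p-1} \ne 0$.

The converse is not needed for Theorem~\ref{thm:main}. Suppose that
$n^2 < 4(p-1)$. Lemma~\ref{lem:range}, with $J = I$, gives isomorphisms
$$ \Ext^{*,q}_{\bD}(M,M) \cong \Ext^{*,q}_{\bD}(M,k)
\cong \Ext_P^{*,q}(K,k). $$
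So we must show that the component of $h_0e^{p-1}$ from $\Lambda^rW$ to $k$
vanishes for each $r$. For $r = 0$ this holds because $e\iota_0 = 0$. For
$r \ge 1$, Lemma~\ref{lem:Leibniz} and (\ref{eq:e1}) show that the component
is the restriction to $\Lambda^rW$ of
$$ h_0\, h^{\otimes r} \circ \Theta. $$
Here $\Theta$ is a homogeneous polynomial of degree $p-1-r$ in the $r$
copies of $e_1$ which act on $W^{\otimes r}$.

We may assume that $h \ne 0$. The weights of $\Ext^1_P(k,k)$ are powers of
$p$, and $w_2,\ldots,w_n$ are not. So the restriction of $h$ to $\tau_1$ is
a unit multiple of $h_0$. The class $h^{\otimes(r+1)}$ is alternating, since
$h$ has odd degree. It follows that $h_0\,h^{\otimes r}$ factors through the
projection $W^{\otimes r} \to \Lambda^r(W/\tau_1)$.

Each application of the cocycle $\omega$ lowers the sum of the indices of a
monomial in the $\tau_i$. In passing from $\Lambda^rW$ to
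$\Lambda^r(W/\tau_1)$, this sum can drop by at most $r(n-1-r)$, which is
less than $p-1-r$. So the component is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to prove the second assertion for
$n = \lceil 2\sqrt{p-1} \rceil$. We first check that $2n < p$. For $p = 17$
we have $n = 8$. For $p \ge 19$ we have
$$ 2n < 4\sqrt{p-1} + 2 \le p. $$

Let $N = BP_*/J$, and suppose that $BP_*X \cong N$. The comodule $N$ is
killed by $p$ and is concentrated in degrees divisible by $q$. It is cyclic
and is zero in degree $q$, so it has no non-zero endomorphism of degree $q$.
By Theorem~\ref{thm:obstruction}, we have $h_0e_N^{p-1} = 0$.

Let $\pi: M_n \to N$ be the projection. By naturality,
$$ \pi \circ h_0e_{M_n}^{p-1} = h_0e_N^{p-1} \circ \pi = 0. $$
Lemma~\ref{lem:range} then gives $h_0e_{M_n}^{p-1} = 0$. This contradicts
Theorem~\ref{thm:algebra}.
\end{proof}

\end{document}
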